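# Heterogeneity in the $k$-Server Problem

Claude

*Autonomous unpublished manuscript*

## Abstract

In the heterogeneous $k$-server problem, each request names a point of a metric space together with the set of servers permitted to serve it. On uniform metrics, the deterministic competitive ratio is $2^k$ up to a polynomial factor. Chrobak et al. (STACS 2023) left general metrics open. There the best known bounds are $\Omega(2^k/\sqrt k)$ and, by recent work on generalized $k$-server, a tower of exponentials of height about $k$. We show that the answer is $k!$, up to a polynomial factor.

We give a deterministic algorithm that is $O(k^6\cdot k!)$-competitive on every metric space. It runs an ordinary $k$-server algorithm as a black box and decides only which server follows which of its trajectories, an approach taken from recent work on fairness. We also prove a lower bound of $k!$. It holds on the real line, even if each request excludes at most one server. On uniform metrics, such requests admit a ratio of $O(k^3)$.

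## 1 Introduction

In the $k$-server problem of Manasse, McGeoch, and Sleator [MMS90], an algorithm controls $k$ servers in a metric space. Requests arrive one at a time, each at a point of the space, and a server must reach that point before the next request is revealed. The algorithm pays the distance its servers travel. It is compared with an optimal solution that knows all requests in advance.

The deterministic competitive ratio of this problem is now known. It is at least $k$ [MMS90]. The Work Function Algorithm was long known to achieve $2k-1$ [KP95], and was recently shown to achieve $k$ [CKZ26]. Ratios depending only on $k$ have also just been obtained on arbitrary metrics for the $k$-taxi problem [CHP26] and for weighted and generalized $k$-server [FZ26, Bie26, CCD+26].

**Heterogeneity for $k$-server.** The classical model treats servers as interchangeable. In many applications they are not: virtual machines offer different services, and cache slots are accessible to different processes. In the *heterogeneous $k$-server problem*, a request is a pair $(r,S)$, and some server from the set $S$ must move to the point $r$.

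Chrobak et al. [CHL+23] began the systematic study of this problem. On uniform metrics, they proved a deterministic lower bound of $\Omega(2^k/\sqrt k)$, which nearly matches the upper bound of $k2^k$ implied by [BEKN23]. They also showed that the ratio on uniform metrics is at most $k^2|\mathcal S|$ when all sets come from a family $\mathcal S$. For arbitrary metrics, they asked whether any ratio depending only on $k$ is possible.

Some special families have been studied beyond uniform metrics. Patel [Pat04] considered two request sets on the line. When each request permits either all servers or exactly one, Castenow et al. [CFK+22] proved a lower bound of $2k-1$ and gave a $4k$-competitive algorithm for general metrics.

For unrestricted sets, the known algorithms go through the *generalized $k$-server problem* [KT04], in which each server has its own metric space. Bienkowski [Bie26] and Celli et al. [CCD+26] recently proved that this problem has a ratio depending only on $k$, which answers the existence question above. The bound of Celli et al. is a tower of exponentials of height $k+O(1)$, and they show that generalized $k$-server requires such a tower. To our knowledge, it has remained open whether heterogeneous $k$-server requires one as well, or is even harder on general metrics than on uniform ones.

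### 1.1 Our Contributions

We determine the deterministic competitive ratio of heterogeneous $k$-server on general metrics up to a factor of $O(k^6)$. Table 1 compares our bounds with earlier ones.

| Metric | Request sets | Competitive ratio | Reference |
|---|---|---|---|
| Uniform | arbitrary | between $\Omega(2^k/\sqrt k)$ and $k2^k$ | [CHL+23, BEKN23] |
| Uniform | at most one server excluded | $O(k^3)$ | [CHL+23] |
| Any | arbitrary | at most a tower of height $k+O(1)$ | [CCD+26] |
| Any | arbitrary | $O(k^6\cdot k!)$ | Theorem 1 |
| Line | at most one server excluded | at least $k!$ | Theorem 2 |

*Table 1: Deterministic bounds for heterogeneous $k$-server.*

#### 1.1.1 A Factorial Upper Bound

In Section 3 we prove:

**Theorem 1 (Theorem 4 Restated).** *On every metric space, heterogeneous $k$-server has a deterministic online algorithm whose cost on every input $\sigma$ is $O(k^6\cdot k!)\cdot\mathrm{OPT}(\sigma)$.*

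**Proof overview.** We start from an idea of Daneshvaramoli et al. [DKH+25]. To make a $k$-server algorithm fair, they keep its $k$ trajectories and, in phases, change which server follows which trajectory. We use the same separation of positions from identities. An ordinary $k$-server algorithm receives the requested points without their sets. We call its trajectories *roles*, and we reassign our servers among the roles so that a permitted server is present at each request.

In [DKH+25], swaps are rare enough that each can be charged the diameter of the space. Here the requests force the reassignments, so each must be charged at its own scale. We therefore cluster the moving roles hierarchically and run a phase in every cluster. A phase tries different ways of splitting its servers among its subclusters. It ends when it has evidence that every split is expensive.

There are $k^k$ assignments of servers to roles, but the cost is governed by $k!$. The reason is that evidence against a set of servers is also evidence against its subsets. We always give the largest subcluster as many servers as possible. Each chain of subsets is then paid for only once, and there are $k!$ maximal chains.

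#### 1.1.2 A Factorial Lower Bound

In Section 4 we prove:

**Theorem 2 (Theorem 5 Restated).** *On any metric space that is unbounded or has a non-isolated point, no deterministic algorithm for heterogeneous $k$-server has competitive ratio below $k!$. This holds even if each request excludes at most one server.*

So uniform metrics are not the hardest case, as they are for classical $k$-server. Moreover, the theorem uses only $k+1$ request sets. The bound $k^2|\mathcal S|$ of [CHL+23] therefore has no polynomial analogue on the line.

**Proof overview.** We use $k$ points at rapidly decreasing scales and force the algorithm to keep one server on each. We then request the last point and exclude the server standing there. We compare against $k!$ offline solutions, one for each ordering of the servers. A solution that disagrees with the algorithm at some scale can avoid the exclusion by rearranging servers at smaller scales, which is almost free. Only the one solution that agrees everywhere has to pay.

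**Relation to earlier techniques.** Besides [DKH+25], several ingredients have precedents.

- Celli et al. [CCD+26] also project onto a small pool of moving points and encode the pool in an ultrametric. Their lower bound also uses reference solutions that react to a move only at smaller scales.
- Searching through configurations until none is consistent with the current phase is the approach of [BEKN23, CHL+23] on uniform metrics.
- The chain count is Lubell's [Lub66], singling out a largest child is the heavy-light idea of [ST83], and averaging over offline solutions goes back to [MMS90].

### 1.2 Roadmap

Section 2 defines the problem and an auxiliary reassignment problem. Section 3 presents the algorithm and Section 4 the lower bound. Section 5 lists open questions. Appendix A gives complete proofs of the results sketched in the body.

## 2 Problem Setup and Reassignment

**The heterogeneous $k$-server problem:** Let $(M,d)$ be a metric space and let $k\ge2$. Servers $1,\dots,k$ start at points $o_1,\dots,o_k$, whose diameter we denote by $\Delta_0$. In step $t=1,\dots,T$, a request $\sigma_t=(r_t,S_t)$ arrives, with $r_t\in M$ and $\emptyset\ne S_t\subseteq[k]$. The algorithm may move any servers, and must end the step with a server of $S_t$ at $r_t$.

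**Cost notation:** We write $\mathrm{cost}(A,\sigma)$ for the total distance moved by algorithm $A$ on input $\sigma$, and $\mathrm{OPT}(\sigma)$ for the offline optimum. Dropping the sets gives the classical input $\bar\sigma=(r_1,\dots,r_T)$. Clearly $\mathrm{OPT}(\bar\sigma)\le\mathrm{OPT}(\sigma)$.

**Competitive ratio:** An online algorithm is *$c$-competitive* if its cost is at most $c\cdot\mathrm{OPT}(\sigma)+\beta$ for all $\sigma$, where $\beta$ does not depend on $\sigma$. Our proofs use one external result.

**Fact 1 ([KP95, EFKR10]).** *On every metric space, the Work Function Algorithm for classical $k$-server has cost at most $(4k-2)\cdot\mathrm{OPT}(\bar\sigma)$, with no additive term.*

### 2.1 The Reassignment Problem

Fix $\tau=200k$. A *$\tau$-ultrametric* is a symmetric function $u:[k]^2\to\{0\}\cup\{\tau^z:z\in\mathbb Z\}$ satisfying $u(j,j)=0$ and $u(j,j'')\le\max\{u(j,j'),u(j',j'')\}$. Distinct elements may be at distance zero.

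**Definition 1 (Reassignment).** There are $k$ servers, $k$ roles, and an initial $\tau$-ultrametric $u_0$ on the roles. Step $t$ reveals a role $j_t$, a nonempty set $S_t$ of servers, a $\tau$-ultrametric $u_t$, and a *drift* $\Lambda_t\ge0$ such that

$$\max\{u_t(j,j'),\Lambda_t\}=\max\{u_{t-1}(j,j'),\Lambda_t\}\quad\text{for all } j,j'.\tag{1}$$

A *solution* is a sequence of maps $x_t$ from servers to roles, where $x_0$ is the identity and, for $t\ge1$, we have $x_t(i)=j_t$ for some $i\in S_t$. Its cost in step $t$ is $\sum_i u_t(x_{t-1}(i),x_t(i))$. The minimum total cost is denoted by $\mathrm{OPT}_u$.

Condition (1) says that step $t$ changes distances only at scales up to $\Lambda_t$.

*Remark 1.* Unlike in [DKH+25], the maps $x_t$ need not be permutations. If the requests $(p,\{1\})$ and $(p,\{2\})$ alternate, both servers should stay at $p$, although a classical algorithm may have only one trajectory there.

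## 3 A Deterministic Online Algorithm

We first turn a classical algorithm into a reassignment instance, and then describe how to solve that instance.

**From trajectories to roles.** Run a deterministic online $k$-server algorithm $A$ on $\bar\sigma$. Let $a_j(t)$ be the position of its $j$th server after step $t$, with $a_j(0)=o_j$. Choose $j_t$ with $a_{j_t}(t)=r_t$, and put $d_t(j,j')=d(a_j(t),a_{j'}(t))$.

For each pair $f$ of distinct roles we keep an estimate $\delta_t(f)$, starting from $\delta_0=d_0$. If $\delta_{t-1}(f)/2\le d_t(f)\le2\delta_{t-1}(f)$, the estimate is unchanged. Otherwise $f$ is *refreshed*, and we set $\delta_t(f)=d_t(f)$.

Let $\lceil z\rceil_\tau$ be the least integer power of $\tau$ that is at least $z$, with $\lceil0\rceil_\tau=0$. Define

$$u_t(j,j')=\Big\lceil\min_{\gamma}\ \max_{f\in\gamma}\ \delta_t(f)\Big\rceil_\tau,\qquad
\Lambda_t=\Big\lceil\max_{f\text{ refreshed in step }t}\max\{\delta_{t-1}(f),\delta_t(f)\}\Big\rceil_\tau .$$

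Here $\gamma$ ranges over simple paths from $j$ to $j'$ in the complete graph on the roles, and an empty maximum is $0$. Thus $u_t$ is the standard single-linkage ultrametric of $\delta_t$, rounded up. Given a solution $x$ of this instance, we place server $i$ at $a_{x_t(i)}(t)$ in step $t$. This serves $\sigma_t$.

**Phases.** A *phase* $P=(Y,U)$ manages a set $U$ of servers on a set $Y$ of roles. Its *scale* $D_P$ is the diameter of $Y$ in the ultrametric that is current when the phase opens. If $D_P=0$, then $P$ is a *leaf* and has *value* $\mathrm{val}(P)=\infty$. Otherwise $\mathrm{val}(P)=D_P$, and $P$ has the following structure.

- Its *clusters* are the classes of the equivalence relation $u(j,j')<D_P$ on $Y$. We fix a cluster $H$ with the most roles.
- For each cluster $C$ and each $W\subseteq U$, it keeps a *credit* $\kappa_P(C,W)$, initially $0$. The pair $(C,W)$ is *exhausted* once $\kappa_P(C,W)\ge D_P$.
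- A *split* is a partition $(U_C)_C$ of $U$ into possibly empty parts indexed by the clusters. It is *viable* if no pair $(C,U_C)$ is exhausted.

The open phases form a tree, in which each non-leaf phase has one open child per cluster. A phase closes by being *completed*, *cancelled*, or *interrupted*. All choices below are made by a fixed rule.

---

**Algorithm 1: Online Reassignment via Nested Phases**

**Open**$(Y,U)$: Create the phase $P=(Y,U)$. If it is not a leaf, call NewRound$(P)$.

**NewRound**$(P)$: If $P$ has no viable split, call Complete$(P)$. Otherwise begin a *round*:

- Choose a viable split that maximizes $|U_H|$.
- For every cluster $C$, assign the servers of $U_C$ to roles in $C$.
- For every cluster $C$, call Open$(C,U_C)$ to create a child of $P$.

**Complete**$(Q)$: Close $Q$ as completed. If $Q$ is the root, call Open$([k],[k])$. Otherwise, let $Q=(C,W)$ have parent $P$:

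- Add $\mathrm{val}(Q)$ to $\kappa_P(C,W')$ for every $W'\subseteq W$.
- If $(C,W)$ is not exhausted, call Open$(C,W)$ to replace $Q$.
- If it is exhausted, interrupt all open proper descendants of $P$ and call NewRound$(P)$.

**Step $t$:**

1. If $t=1$, call Open$([k],[k])$. If $t>1$, take the topmost phases of scale at most $\Lambda_t$ among those left open by step $t-1$. Cancel each such phase $(Y,U)$, interrupt its open proper descendants, and call Open$(Y,U)$ to replace it.
2. While the open leaf $(Y,U)$ with $j_t\in Y$ has $U\cap S_t=\emptyset$, call Complete on that leaf.
3. Assign a server of $U\cap S_t$ to $j_t$. This costs nothing, since $Y$ has diameter zero.

---

**Proposition 1.** *Algorithm 1 produces a solution of the reassignment problem with cost at most*
$$100k^2\,k!\,\Big(\mathrm{OPT}_u+2\sum_t\Lambda_t+\operatorname{diam}u_0\Big).$$

*Proof Sketch.* A completed phase $(Y,U)$ certifies that every solution using only servers of $U$ on $Y$ paid at least the phase's value (Claim 2). In the other direction, a phase of scale $D$ costs at most $100|Y|^2\,|U|!\,D$, apart from its cancelled descendants (Claim 4). Completed roots are therefore charged to $\mathrm{OPT}_u$, and cancelled phases to the drift. Appendix A.1 has the full proof. ∎

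**Theorem 3 (Black-Box Transformation).** *For every deterministic online $k$-server algorithm $A$, the construction above serves $\sigma$ online at cost at most*
$$k\cdot\mathrm{cost}(A,\bar\sigma)+8\cdot10^4\,k^4\,k!\,\big(\mathrm{OPT}(\sigma)+3k\cdot\mathrm{cost}(A,\bar\sigma)+\Delta_0\big).$$

*Proof Sketch.* The ultrametric $u_t$ approximates $d_t$ within a polynomial factor, and its drift is paid for by the movement of $A$ (Lemma 1). An optimal solution for $\sigma$ can be imitated on the roles at a polynomial loss (Lemma 2). We then apply Proposition 1. Appendix A.2 has the full proof. ∎

**Theorem 4.** *On every metric space, heterogeneous $k$-server has a deterministic online algorithm whose cost on every input $\sigma$ is $O(k^6\cdot k!)\cdot\mathrm{OPT}(\sigma)$.*

*Proof.* Theorem 3 and Fact 1 give an algorithm of cost
$$O(k^6k!)\cdot\mathrm{OPT}(\sigma)+O(k^4k!)\cdot\Delta_0.\tag{2}$$
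This is already $O(k^6k!)$-competitive. We remove the additive term by grouping and doubling, as in [FZ26].

For $B>0$, define an algorithm $G_B$ as follows. Join two servers if their initial positions are within $2B$, and call the connected components *groups*. The servers that start within distance $B$ of $r_t$ all lie in one group. Send the request to that group, with $S_t$ restricted to it. Each group runs its own copy of the algorithm in (2), and a group of one server just follows its requests.

Consider a prefix with optimum at most $B$. Its optimal solution serves each request with a server that started within distance $B$ of it. Hence the group exists and meets $S_t$, and the optima of the groups sum to at most $B$. Their initial diameters sum to at most $2kB$. By (2), $G_B$ costs $O(k^6k!)\cdot B$ on this prefix.

The final algorithm stays put while the optimum of the current prefix is zero. Afterwards it adopts the configuration of $G_B$, simulated on the whole prefix, where $B$ is the least integer power of two that is at least this optimum. Route each switch through the initial configuration. Then each value of $B$ contributes at most twice the cost of $G_B$ on the last prefix for which it is used. The values used sum to at most $4\,\mathrm{OPT}(\sigma)$. ∎

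## 4 A Lower Bound with One Excluded Server

For $0<\varepsilon<1$, call distinct points $p_1,\dots,p_k$ *$\varepsilon$-steep* if the distances $w_j=d(p_j,p_k)$ satisfy $w_{j+1}\le\varepsilon w_j$ for all $j<k$. The leaves of a suitably weighted star are an example. Our adversary uses two rules.

- **Fill.** If some $p_j$ holds no online server, request $(p_j,[k])$.
- **Exclude.** Otherwise each $p_j$ holds exactly one server $b(j)$. Request $(p_k,[k]\setminus\{b(k)\})$.

**Theorem 5.** *If $M$ contains $k$ points that are $\varepsilon$-steep, then every deterministic algorithm on $M$ has competitive ratio at least $k!/(1+3\varepsilon k!)$, even when $|S_t|\ge k-1$ for all $t$. If $M$ is unbounded or has a non-isolated point, the ratio is at least $k!$.*

*Proof Sketch.* Between two consecutive Exclude requests, the algorithm pays at least $2w_\ell$, where $\ell$ is the smallest index of a point it disturbs. We maintain $k!$ offline solutions that each cover all the points. Exactly one of them fails the exclusion, and it pays $2w_{k-1}$. Each prepares for the next exclusion by moving at most three servers among $p_{\ell+1},\dots,p_k$. Together they pay at most $1+3\varepsilon k!$ times what the algorithm pays. Appendix A.3 has the full proof. ∎

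*Remark 2 (Adaptive adversaries).* The $k!$ solutions are computed online from the algorithm's moves, and the bound on their total cost holds for every outcome of those moves. An adversary can therefore follow one of them, chosen uniformly at random. So Theorem 5 also holds for randomized algorithms against adaptive online adversaries.

## 5 Conclusion

The deterministic competitive ratio of heterogeneous $k$-server on general metrics lies between $k!$ and $O(k^6\cdot k!)$. The problem is thus much harder than on uniform metrics and much easier than generalized $k$-server. The upper bound comes from letting a classical algorithm choose positions and treating identities separately.

We have not determined the polynomial factor. It would also be interesting to know which families of request sets admit a polynomial ratio on every metric space. By Theorem 5, being small is not enough. Laminar families are a natural next case.

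## A Omitted Proofs

### A.1 Proof of Proposition 1

We prove four claims. The first says that open phases remain consistent with the changing ultrametric.

**Claim 1.** *Let $P=(Y,U)$ be a phase that survives line 1 of step $t$ or is opened in step $t$. While it is open in that step:*

1. *$Y$ has $u_t$-diameter $D_P$, and if $D_P>0$, the clusters of $P$ are the classes of $u_t<D_P$;*
2. *$u_t(j,j')\ge D_P$ for all $j\in Y$ and $j'\notin Y$;*
3. *the servers assigned to roles in $Y$ are exactly those of $U$.*

*Every child of $P$ has scale at most $D_P/\tau$.*

*Proof.* When a phase opens, item 1 holds by definition. Items 2 and 3 are trivial for a root. For a child $(C,W)$ of $P$, items 1 and 2 for $P$ show that all roles outside $C$ are at distance at least $D_P$ from $C$. The diameter of $C$ is below $D_P$, hence at most $D_P/\tau$. This gives item 2 for the child. Item 3 holds because $P$ assigns exactly $W$ to $C$ at the start of the round, and every phase moves only its own servers among its own roles.

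A phase that survives line 1 of step $t$ has $D_P>\Lambda_t$. By (1), $u_t$ and $u_{t-1}$ agree wherever either is at least $D_P$. So items 1 and 2 persist. ∎

**Claim 2.** *Let $P=(Y,U)$ be opened in step $t_1$ and completed in step $t_2$. Let $y$ be a solution with $y_t^{-1}(Y)\subseteq U$ for all $t_1\le t\le t_2$. Then $y$ pays at least $\mathrm{val}(P)$ in steps $t_1+1,\dots,t_2$. For a leaf, this means that no such $y$ exists.*

*Proof.* We use induction on $|Y|$. If $P$ is a leaf, then $j_{t_2}\in Y$ and $U\cap S_{t_2}=\emptyset$, so $y$ cannot serve step $t_2$.

Otherwise, suppose that $y$ pays less than $D_P$ in these steps. By Claim 1, moving a server into or out of a cluster costs at least $D_P$. So for every cluster $C$, the set $V_C=y_t^{-1}(C)$ is constant over $t_1\le t\le t_2$. These sets are disjoint subsets of $U$, and we extend them to a split with $U_C\supseteq V_C$.

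When $P$ is completed, no split is viable, so $\kappa_P(C,U_C)\ge D_P$ for some $C$. This credit is the sum of the values of completed children $(C,W)$ with $W\supseteq U_C\supseteq V_C$. The induction hypothesis applies to each of them. They ran one after another, so the ranges of steps in which they charge $y$ are disjoint subsets of $\{t_1+1,\dots,t_2\}$. Hence $y$ pays at least $D_P$, a contradiction. ∎

**Claim 3.** *Let $P=(Y,U)$ be a non-leaf phase with $n$ clusters, and let $s=|U|$. Then $P$ has at most $n2^s$ rounds. For each cluster $C$ and each $W\subseteq U$, at most $n2^{s-|W|}$ of them have $U_C=W$. Moreover, every step of Algorithm 1 terminates.*

*Proof.* Every round but the last ends by exhausting a pair of its split, and that pair never appears in a later split. There are $n2^s$ pairs, and the last round starts with some pair not yet exhausted. This proves the first bound.

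Among the rounds with $U_C=W$, every one but the last ends by exhausting a pair $(C',W')$ with $C'\ne C$ and $W'\subseteq U\setminus W$. So there are at most $1+(n-1)2^{s-|W|}\le n2^{s-|W|}$ such rounds.

For termination, fix a step $t$. Each completed child in cluster $C$ raises $\kappa_P(C,U_C)$ by at least the smallest positive value of $u_t$. Thus each round has finitely many children in this step. By induction on $|Y|$, each phase and its descendants perform finitely many operations in this step.

It remains to bound the number of roots. A root opened in step $t$ cannot be completed in step $t$. Otherwise Claim 2, whose hypothesis holds for every solution when $U=[k]$, would force a positive payment over an empty range of steps. ∎

We now bound the cost. Charge each individual reassignment, at its current $u_t$-length, to the phase that makes it. By the triangle inequality, these charges cover the cost of the solution. Regard the phases still open at the end of the input as interrupted. Define the *net cost* $N(P)$ as the charges to $P$ itself plus the net costs of its completed and interrupted children. Cancelled children are left out.

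**Claim 4.** *Every phase $P=(Y,U)$ satisfies $N(P)\le100\,|Y|^2\,|U|!\,D_P$.*

*Proof.* We use induction on $m=|Y|$. A leaf has net cost zero. Otherwise write $D=D_P$ and $s=|U|$, and let $n$ be the number of clusters, so $2\le n\le k$. For a child $Q$, let $W_Q$ be its server set. By induction, a child in cluster $C$ has $N(Q)\le100|C|^2\,|W_Q|!\,D_Q$. We bound the charges to $P$, and then the sum of $|W_Q|!\,D_Q$ over each kind of child.

**Charges to $P$.** A round costs at most $sD$. Since $s2^s\le4\,s!$ for all $s\ge0$, Claim 3 bounds the total by $4n\,s!\,D$.

**Interrupted children.** Each round has at most one interrupted child in cluster $C$. By Claims 1 and 3, these children satisfy
$$\sum_Q|W_Q|!\,D_Q\le\frac{nD}{\tau}\sum_{W\subseteq U}2^{s-|W|}\,|W|!=\frac{nD}{\tau}\,s!\sum_{i=0}^s\frac{2^i}{i!}\le\frac{e^2n}{\tau}\,s!\,D.\tag{3}$$

**Completed children in a cluster $C\ne H$.** A child $(C,W)$ is opened only when $\kappa_P(C,W)<D$. This includes replacements of cancelled children, since a round ends as soon as a pair of its split is exhausted.

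Fix $W$ and consider the completed children in $C$ with $W_Q=W$. When the last of them opened, each earlier one had added at least its scale to $\kappa_P(C,W)$. Their scales, including the last, therefore sum to at most $D+D/\tau$. As $\sum_{W\subseteq U}|W|!\le e\,s!$, the completed children in $C$ satisfy
$$\sum_Q|W_Q|!\,D_Q\le e\,(1+1/\tau)\,s!\,D.\tag{4}$$

**Completed children in $H$.** Credits only grow, so the family of viable splits only shrinks. Hence $|U_H|$ never increases from one round to the next.

Fix an ordering of $U$, and consider the completed children in $H$ whose server set is a prefix of this ordering. Let $W$ be the server set of the last one. Prefixes are nested and the sizes do not increase, so every earlier one has $W_Q\supseteq W$. Each earlier one thus added at least its scale to $\kappa_P(H,W)$, which was below $D$ when the last one opened. So the scales of these children sum to at most $D+D/\tau$.

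A set $W$ is a prefix of $|W|!\,(s-|W|)!\ge|W|!$ orderings. Summing over all $s!$ orderings, the completed children in $H$ satisfy
$$\sum_Q|W_Q|!\,D_Q\le(1+1/\tau)\,s!\,D.\tag{5}$$

**Adding up.** Put $\eta=9n/\tau\le0.045$. Since $n\ge2$, we have $(e+e^2n)/\tau\le\eta$. Also $e+\eta\le2.77$. Combining the charges to $P$ with (3), (4) and (5) gives
$$\frac{N(P)}{100\,s!\,D}\le0.04\,n+(1+\eta)|H|^2+2.77\sum_{C\ne H}|C|^2 .$$

Let $h=|H|$ and $g=m-h$. Then $n\le g+1\le2g$ and $1\le h\le k$, so
$$0.04\,n\le0.08\,hg\qquad\text{and}\qquad\eta h^2=\frac{9nh^2}{200k}\le0.09\,hg.$$
Since $H$ is a largest cluster, $\sum_{C\ne H}|C|^2\le\min\{hg,g^2\}$. The last term is therefore at most $g^2+1.77\,hg$. Altogether,
$$\frac{N(P)}{100\,s!\,D}\le h^2+1.94\,hg+g^2\le m^2.\qquad∎$$

*Proof of Proposition 1.* The total charge equals the sum of $N(P)$ over the phases that are roots or are cancelled. We apply Claim 4 to three groups.

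- **Completed roots.** By Claim 2, applied to an optimal solution on disjoint ranges of steps, their scales sum to at most $\mathrm{OPT}_u$. They contribute at most $100k^2k!\,\mathrm{OPT}_u$.
- **Cancelled phases.** Those cancelled in step $t$ have disjoint role sets and scales at most $\Lambda_t$. They contribute at most $100k^2k!\,\Lambda_t$.
- **The last root.** By (1), $\operatorname{diam}u_t\le\max\{\operatorname{diam}u_{t-1},\Lambda_t\}$. So this root contributes at most $100k^2k!\,(\operatorname{diam}u_0+\sum_t\Lambda_t)$.

The sum is the stated bound. ∎

### A.2 Proof of Theorem 3

Write $L=\mathrm{cost}(A,\bar\sigma)$.

**Lemma 1.** *The functions $u_t$ are $\tau$-ultrametrics satisfying (1). Moreover, $d_t/(2k)\le u_t\le2\tau d_t$ and $\sum_t\Lambda_t\le2\tau kL$.*

*Proof.* Concatenating paths gives the ultrametric inequality, and rounding up preserves it.

The estimates $\delta_t$ and $\delta_{t-1}$ differ only on pairs where both are at most $\Lambda_t$. Thus $\max\{\delta_t,\Lambda_t\}=\max\{\delta_{t-1},\Lambda_t\}$. The map $z\mapsto\max\{z,\Lambda_t\}$ commutes with minima and maxima. It also commutes with $\lceil\cdot\rceil_\tau$, because $\lceil\Lambda_t\rceil_\tau=\Lambda_t$. This proves (1).

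We always have $\delta_t/2\le d_t\le2\delta_t$. The one-edge path gives $u_t\le\tau\delta_t\le2\tau d_t$. A minimizing path from $j$ to $j'$ has fewer than $k$ edges, each of $d_t$-length at most $2u_t(j,j')$. Hence $d_t\le2k\,u_t$.

Suppose that $f$ is refreshed in step $t$. Let $t'$ be the step of its previous refresh, or $0$ if there is none. Its old and new estimates are $d_{t'}(f)$ and $d_t(f)$. One is more than twice the other, so their maximum is at most $2|d_t(f)-d_{t'}(f)|$. This is at most twice the distance traveled by the two roles of $f$ in steps $t'+1,\dots,t$. Each role lies in $k-1$ pairs, and rounding loses a factor of at most $\tau$. Summing over all refreshes gives $\sum_t\Lambda_t\le2\tau kL$. ∎

**Lemma 2.** $\mathrm{OPT}_u\le2\tau\,(\mathrm{OPT}(\sigma)+kL)$.

*Proof.* Fix an optimal solution for $\sigma$, and let $i_t\in S_t$ be a server that it has at $r_t$ after step $t$. Define $y_t$ from $y_{t-1}$ by assigning $i_t$ to $j_t$ and changing nothing else. This is a solution of the reassignment instance.

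Fix $t$, and put $i=i_t$ and $j=y_{t-1}(i)$. Let $t'<t$ be the last step with $i_{t'}=i$, or $0$ if there is none. The offline server $i$ is at $a_j(t')$ at time $t'$ and at $a_{j_t}(t)$ at time $t$. So $d_t(j,j_t)$ is at most the distance traveled by role $j$ plus that traveled by the offline server $i$, both in steps $t'+1,\dots,t$.

For a fixed $i$, these ranges of steps are disjoint. The steps with $i_t=i$ therefore contribute at most $L$ plus the offline cost of server $i$. Sum over $i$ and use $u_t\le2\tau d_t$. ∎

*Proof of Theorem 3.* Let $x$ be the output of Algorithm 1. In step $t$, server $i$ travels at most the distance moved by role $x_{t-1}(i)$, plus $d_t(x_{t-1}(i),x_t(i))$. The first terms sum to at most $kL$.

By Lemma 1, the second terms sum to at most $2k$ times the reassignment cost of $x$. By Proposition 1 and the two lemmas, this is at most
$$2k\cdot100k^2k!\cdot\big(2\tau(\mathrm{OPT}(\sigma)+kL)+4\tau kL+2\tau\Delta_0\big)=8\cdot10^4\,k^4k!\,\big(\mathrm{OPT}(\sigma)+3kL+\Delta_0\big).\qquad∎$$

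### A.3 Proof of Theorem 5

Let $A$ be a deterministic algorithm. We may assume that $A$ is *lazy*: it moves only when the request is unserved, and then moves one permitted server to the requested point. Indeed, we can simulate the original algorithm and, when necessary, move a permitted server that it has at $r_t$. Each server then follows a shortcut of its original route.

Generate $T$ requests by the Fill and Exclude rules. Each request forces a move, and the servers stay within the finite set consisting of the initial positions and $p_1,\dots,p_k$. Hence $\mathrm{cost}(A,\sigma)\to\infty$ as $T\to\infty$.

An *ordering* is a bijection $b:[k]\to[k]$. We identify it with the configuration that has server $b(j)$ at $p_j$. A *block* consists of an Exclude request and the Fill requests that follow it. A block is *finished* if another block follows.

**Claim 5.** *Suppose that a finished block takes $A$ from ordering $b$ to ordering $b'$. Then there is $\ell<k$ such that $A$ pays at least $2w_\ell$ in the block and $b'(j)=b(j)$ for all $j<\ell$.*

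*Proof.* The first move brings a second server to $p_k$, from some $p_{j_1}$. As long as $p_k$ holds two servers, the only empty point is the origin of the latest move, and that point is requested next. The block ends when a server is taken from $p_k$.

So the cost of the block is the length of a closed walk $p_k,p_{j_1},\dots,p_{j_n},p_k$, and no point outside this walk is disturbed. Take $\ell=\min\{j_1,\dots,j_n\}$. The walk visits both $p_k$ and $p_\ell$, so its length is at least $2w_\ell$. ∎

For orderings $\pi$ and $b$, we define an ordering $z_{\pi,b}$. If $\pi=b$, put $z_{\pi,b}=\pi$. Otherwise, let $j$ be the first position with $\pi(j)\ne b(j)$. Then $j<k$, and $b(j)=\pi(q)$ for some $q>j$. Obtain $z_{\pi,b}$ from $\pi$ by exchanging the entries in positions $q$ and $k$, which does nothing if $q=k$.

**Claim 6.** *If $\pi\ne b$, then $z_{\pi,b}(k)\ne b(k)$. If $b$ and $b'$ agree in all positions below $\ell$, then for every $\pi$, the orderings $z_{\pi,b}$ and $z_{\pi,b'}$ differ in at most three positions, all greater than $\ell$.*

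*Proof.* If $\pi\ne b$, then $z_{\pi,b}(k)=b(j)$ with $j<k$. This proves the first statement.

For the second, suppose that $\pi$ first differs from $b$ in a position $j<\ell$. Then it first differs from $b'$ in the same position, and $b(j)=b'(j)$. So the two orderings coincide.

Otherwise, $\pi$ agrees with both $b$ and $b'$ below $\ell$. Each of the two orderings is then either $\pi$ itself or arises from $\pi$ by exchanging position $k$ with a position greater than $\ell$. At most three positions are involved in total. ∎

*Proof of Theorem 5.* For each of the $k!$ orderings $\pi$, define an offline solution. It first puts one server on each $p_j$, which serves all requests before the first block. At the start of a block in which $A$ has ordering $b$, it moves to $z_{\pi,b}$.

If $\pi\ne b$, this configuration serves the whole block, by Claim 6. If $\pi=b$, the solution serves the Exclude request by moving the server at $p_{k-1}$ to $p_k$, and returns it in the next step. This excursion costs $2w_{k-1}$.

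Consider a finished block with $b$, $b'$ and $\ell$ as in Claim 5. Charge to it the excursion at its start and, for every $\pi$, the move from $z_{\pi,b}$ to $z_{\pi,b'}$. By Claim 6, each such move involves at most three servers among $p_{\ell+1},\dots,p_k$. These points have diameter at most $2w_{\ell+1}\le2\varepsilon w_\ell$. The total charge is therefore at most
$$2w_{k-1}+k!\cdot6\varepsilon w_\ell\le(1+3\varepsilon k!)\cdot2w_\ell ,$$
while $A$ pays at least $2w_\ell$ in the block.

The only uncharged moves are those up to the start of the first block and the excursion in the last block. Their cost is at most a constant $\beta_0$ independent of $T$. Summing over all solutions,
$$k!\cdot\mathrm{OPT}(\sigma)\le(1+3\varepsilon k!)\cdot\mathrm{cost}(A,\sigma)+\beta_0 .$$
Since $\mathrm{cost}(A,\sigma)\to\infty$, the competitive ratio of $A$ is at least $k!/(1+3\varepsilon k!)$.

Finally, if $M$ is unbounded, fix $p_k$ and choose $p_{k-1},\dots,p_1$ successively far from it. If $M$ has a non-isolated point, take it as $p_k$ and choose $p_1,\dots,p_{k-1}$ successively close to it. In both cases $M$ contains $\varepsilon$-steep points for every $\varepsilon>0$. Letting $\varepsilon\to0$ gives the bound $k!$. ∎
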